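\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathbb U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\dec}{\mathrm{dec}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Td}{Td}

\begin{document}
\title{Stokes filtrations and Kontsevich's conjecture for standard flips}
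\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\dashrightarrow X'$ be a standard flip with center $Z$, and suppose that some line bundle has degree one on the flipping lines. We prove that if $X'$ and $Z$ satisfy Kontsevich's conjecture on the quantum spectrum and semiorthogonal decompositions, then so does $X$, at every point of its big quantum cohomology. Convergence and Gamma Conjecture II are inherited in the same way. The proof combines Mellin--Barnes integrals on a master space with a $\bar\partial$-problem that makes the formal decomposition of quantum connections analytic.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. We set the Novikov variables to $1$ and consider the big quantum product $\star_t$ on $H^*(X)=H^*(X,\C)$, for $t\in H^{\rm ev}(X)$. Its structure constants are series in the monomials $e^{t_2\cdot d}$, where $t_2\in H^2(X)$, and in the coordinates of $t$ of degree at least $4$. Let $\cU_X$ be the interior of their domain of absolute convergence. We say that the quantum cohomology of $X$ \emph{converges} if $\cU_X\ne\emptyset$. The set $\cU_X$ is connected: it is stable under shrinking the coordinates of degree at least $4$, and the slice where they vanish is convex.

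Let $E(t)$ be the Euler vector field and $\mu=(\deg-n)/2$. The quantum connection
\[
\nabla_{z\partial_z}=z\partial_z-\frac{E(t)\star_t}{z}+\mu,\qquad
\nabla_{\phi}=\partial_\phi+\frac{\phi\,\star_t}{z}
\]
has the fundamental solution
\[
\Phi_X(t,z)=S(t,z)\,z^{-\mu}z^{c_1(X)}\,\hG_X ,
\]
where $S$ is the descendant $S$-operator and $\hG_X$ is the Gamma class \cite{Ir09,KKP}. For $\alpha\in H^*(X)$ and $\theta\in\mathbb R$ put
\[
h_\alpha(t,\theta)=\limsup_{\varrho\to0^+}\ \varrho\log\|\Phi_X(t,\varrho e^{i\theta})\alpha\|,\qquad
F^X_a(t,\theta)=\{\alpha: h_\alpha(t,\theta)<-a\}.
\]
Here $a$ is any real number not of the form $\re(ue^{-i\theta})$ with $u$ an eigenvalue of $E(t)\star_t$. We call $F^X_\bullet$ the \emph{Stokes filtration}.

Chern characters and Todd classes will be rescaled by $(2\pi i)^{\deg/2}$. The projection onto an admissible subcategory $\cC\subset D^b(X)$ is a Fourier--Mukai functor \cite{Kuz}. Let $H(\cC)\subset H^*(X)$ be the image of its cohomological transform. We use the following form of Kontsevich's conjecture \cite[Conjecture 1]{SS}, which includes the compatibility with the Gamma structure proposed in \cite{GGI,SaSh}.

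\begin{conjecture}\label{conj}
The quantum cohomology of $X$ converges. For every $t\in\cU_X$ and every $\theta$, there is a decreasing chain of admissible subcategories $\cD_a\subset D^b(X)$ with $H(\cD_a)=F_a^X(t,\theta)$.
\end{conjecture}

For general $\theta$, such a chain is a semiorthogonal decomposition with one component for each eigenvalue. It corresponds to parallel Gabrielov paths, and other systems of paths are reached by mutation. Gamma Conjecture II \cite{GGI} is the case in which, for general $t$, each component is generated by an exceptional object.

\subsection{Semiorthogonal decompositions for flips}
Let $p:X\to\bar X$ be a birational contraction to a normal projective variety. Assume that its exceptional locus $j:F\hookrightarrow X$ is a projective bundle $\pi:\PP(V)\to Z$ over a smooth connected $Z\subset\bar X$, with normal bundle $\pi^*V'(-1)$. Write
\[
r=\operatorname{rank}V>s=\operatorname{rank}V'\ge1,\qquad \nu=r-s .
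\]
Let $\tau:\widehat X\to X$ be the blow-up of $F$. Let $\tau':\widehat X\to X'$ contract the exceptional divisor onto $j':F'=\PP(V')\hookrightarrow X'$, with $X'$ smooth and projective. This is a \emph{standard flip}. For $s=1$ it is a smooth blow-down.

We call the flip \emph{primitive} if some line bundle $\cL$ on $X$ has degree one on the lines in the fibers of $\pi$. This is automatic for blow-ups, and it is automatic when $\nu=1$, where one takes $\cL=K_X^{-1}$.

Put $k_0=\lfloor\nu/2\rfloor$. Throughout, $m$ runs over $-k_0,\dots,\nu-1-k_0$. By \cite{BO,BFR}, the functors $R\tau_*L\tau'^*$ and $j_*(\pi^*(-)\otimes\cO_F(m))$ are fully faithful, and
\begin{equation}\label{sod}
D^b(X)=\langle D^b(Z)_{-k_0},\dots,D^b(Z)_{-1},D^b(X'),D^b(Z)_0,\dots,D^b(Z)_{\nu-1-k_0}\rangle .
\end{equation}
With $H=c_1(\cO_F(1))$, their cohomological transforms are
\[
\UU\alpha'=\tau_*(\Td(T\tau)\,\tau'^*\alpha'),\qquad
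\Psi_m\gamma=(2\pi i)^s j_*\bigl(e^{2\pi imH}\Td(N_{F|X})^{-1}\pi^*\gamma\bigr).
\]

\subsection{Main results}
Shen and Shoemaker \cite{SS} relate \eqref{sod} to the quantum spectrum at one limiting point, where only the contracted curves are counted. At that point $X'$ and each copy of $Z$ contribute a single eigenvalue, so their own quantum spectra are invisible. Our first theorem includes all curve classes and all even parameters.

\begin{theorem}\label{thm:A}
Let $X\dashrightarrow X'$ be a primitive standard flip with center $Z$. Assume that the quantum cohomologies of $X'$ and $Z$ converge.
\begin{enumerate}
\item The quantum cohomology of $X$ converges.
\item There are a nonempty open set $B\subset\cU_X$, a local biholomorphism $(t',(t_m)_m):B\to\cU_{X'}\times\cU_Z^{\,\nu}$, and an open interval of directions $\theta$, such that for $t\in B$
\begin{equation}\label{main}
F_a^X(t,\theta)=\UU\,F_a^{X'}(t',\theta)\ \oplus\ \bigoplus_m\Psi_mF_a^Z(t_m,\theta).
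\end{equation}
The spectrum at $t$ is the union of the spectra at $t'$ and the $t_m$. Under $u\mapsto\re(ue^{-i\theta})$, these $\nu+1$ spectra map into disjoint intervals.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
Let $X\dashrightarrow X'$ be a primitive standard flip with center $Z$.
\begin{enumerate}
\item If $X'$ and $Z$ satisfy Conjecture~\ref{conj}, then so does $X$. For general $t$, the components of $D^b(X)$ are equivalent to those of $D^b(X')$ together with $\nu$ copies of those of $D^b(Z)$.
\item If $X'$ and $Z$ satisfy Gamma Conjecture II, then so does $X$.
\item Assume convergence for $X'$ and $Z$. Then all Stokes filtrations of $X$ are defined over the rational structure $(2\pi i)^{\deg/2}H^*(X,\mathbb Q)$ if and only if the same holds for both $X'$ and $Z$.
\end{enumerate}
\end{theorem}

The property in (3) is the rationality conjectured by Katzarkov--Kontsevich--Pantev \cite{KKP}. Theorem~\ref{thm:A} and parts (1) and (3) require no semisimplicity, Fano condition, mirror, or splitting of $V$ and $V'$. Here are two unconditional consequences.

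\begin{corollary}\label{cor}
Gamma Conjecture II holds for:
\begin{enumerate}
\item the Fano variety of $(g-2)$-planes in a smooth intersection of two quadrics in $\PP^{2g}$, for every $g\ge2$;
\item the Fano model of the blow-up of $\PP^4$ at eight general points.
\end{enumerate}
\end{corollary}

\begin{remark}[Scope]
We do not prove Conjecture~\ref{conj} for all varieties. We also do not treat flops or non-primitive flips, and we do not show that the categorical statement descends from $X$ to $X'$. Primitivity is used only to construct the master space.
\end{remark}

\begin{remark}[Related works]
The formal decomposition of quantum connections is due to Iritani \cite{Ir23} for blow-ups and to Gu--Yu--Yu \cite{GYY} for simple wall-crossings. It is our main input. Its analytic lift, and the agreement of that lift with the derived category, are stated as expectations in \cite[\S1.1]{Ir23}. Such results were proved for certain toric blow-ups in \cite{Ir20}, and Milanov--Xia \cite{MX} treated blow-ups at points. For other recent work on Gamma Conjecture II and on convergence, see \cite{HKLS,McL,Ir26b}.

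Section~\ref{s:asym} strengthens the computation of \cite{SS}. For general $X$ that paper gives growth bounds, whereas we need the full asymptotic expansion. The grade restriction in our contour integrals follows \cite{HR,CIJ}. Reconstruction by Birkhoff factorization comes from \cite[\S5.8]{Ir23} and \cite{HYZZ}. Section~\ref{s:glue} is a form of the Malgrange--Sibuya construction; Cotti \cite{Cot} used a related Riemann--Hilbert method to prove convergence in the semisimple case.
\end{remark}

\subsection{Plan of the paper}
Section~\ref{s:stokes} reduces Conjecture~\ref{conj} to a single general point. Section~\ref{s:master} constructs the master space and recalls the formal decomposition. Section~\ref{s:asym} computes the asymptotics at the extremal point, and Section~\ref{s:glue} deforms them and proves the two theorems. Section~\ref{s:ex} treats the examples.

\section{Stokes filtrations}\label{s:stokes}

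Along a ray $z=e^{i\theta}/\xi$, a flat section $f$ satisfies $df/d\xi=(-e^{-i\theta}E\star_t+\mu/\xi)f$. By Perron's theorem on asymptotically constant systems, each $h_\alpha(t,\theta)$ with $\alpha\neq0$ equals $-\re(ue^{-i\theta})$ for some eigenvalue $u$. Moreover, $\dim F_a$ is the total multiplicity of the $u$ with $\re(ue^{-i\theta})>a$.

In the $t$ and $\theta$ directions the connection has size $O(1/|z|)$. By Gronwall's inequality, $h_\alpha$ is locally Lipschitz in $(t,\theta)$. Hence $F_a(t,\theta)$ is locally constant in $(t,\theta,a)$ wherever it is defined.

Let $\chi(\alpha,\beta)=\int_X(e^{\pi i\deg/2}\alpha)\,\beta\,\Td(TX)$ be the Mukai pairing. Unitarity of $S$ and the reflection formula for $\Gamma$ give
\begin{equation}\label{pairing}
\bigl(\Phi_X(t,e^{-\pi i}z)\alpha,\ \Phi_X(t,z)\beta\bigr)=e^{-\pi in/2}\chi(\alpha,\beta).
\end{equation}
Call $\theta$ \emph{general} at $t$ if distinct eigenvalues have distinct values of $\re(ue^{-i\theta})$. These values then order the eigenvalues, and we write $F_{\ge u}\supset F_{>u}$ for the two steps of $F_\bullet(t,\theta)$ adjacent to $u$.

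\begin{lemma}\label{l:split}
Let $\theta$ be general at $t$. There is a decomposition $H^*(X)=\bigoplus_uV_u$ such that $\chi(V_u,V_v)=0$ for $u>v$, and
\[
F_a(t,\varphi)=\bigoplus_{\re(ue^{-i\varphi})>a}V_u\qquad\text{for all }\varphi\in[\theta,\theta+\pi].
\]
\end{lemma}

\begin{proof}
Put $g_\alpha(\varphi)=h_\alpha(t,\varphi)+\re(ue^{-i\varphi})$. Let $V_u$ consist of those $\alpha$ with $g_\alpha\le0$ at both $\theta$ and $\theta+\pi$. By counting dimensions, $\dim V_u$ is at least the multiplicity of $u$.

Let $0\ne\alpha\in V_u$. Local constancy gives $g_\alpha\le0$ near both endpoints. Now $g_\alpha$ is the Phragm\'en--Lindel\"of indicator of a function of exponential type in $1/z$, so it is trigonometrically convex. It follows that $g_\alpha\le0$ on the whole interval, and that $g_\alpha(\theta)+g_\alpha(\theta+\pi)\ge0$. Thus $g_\alpha(\theta)=0$, which means $V_u\cap F_{>u}=0$.

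The decomposition and the formula for $F_a(t,\varphi)$ now follow by dimension. For $u>v$, the left side of \eqref{pairing} tends to zero on $V_u\times V_v$ along $\arg z=\theta+\pi$.
\end{proof}

Let $\cU_X^\circ$ be the locus where the number of distinct eigenvalues is maximal. Its complement in $\cU_X$ is a proper analytic subset, so $\cU_X^\circ$ is connected and dense.

\begin{prop}\label{p:onepoint}
Suppose that a chain as in Conjecture~\ref{conj} exists at one $t\in\cU_X^\circ$, for one general $\theta$. Then such a chain exists for all $t\in\cU_X$ and all $\theta$. For $t\in\cU_X^\circ$ and general $\theta$, its components are the same up to equivalence. Rationality of the Stokes filtration propagates in the same way.
\end{prop}

\begin{proof}
Put $\cC_u=\cD_{\ge u}\cap\cD_{>u}^{\perp}$. Then $H(\cC_u)$ is the right $\chi$-orthogonal of $F_{>u}$ in $F_{\ge u}$, which equals $V_u$ by Lemma~\ref{l:split}. Any subset of the $\cC_u$ generates an admissible subcategory. By the lemma, these subcategories realize $F_\bullet(t,\varphi)$ for every $\varphi\in[\theta,\theta+\pi]$. For general $\varphi$ the successive quotients are equivalent to the $\cC_u$. The same argument with left orthogonals covers $[\theta-\pi,\theta]$. Repeating it covers all directions at $t$.

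Near a point of $\cU_X^\circ$ no eigenvalue splits. So, in a general direction, the entire flag is locally constant. The set of points of $\cU_X^\circ$ at which chains exist is therefore open and closed. At any other point of $\cU_X$, the flag is a coarsening of the flag at a nearby point of $\cU_X^\circ$.

For rationality, replace admissible subcategories by rational subspaces. The filtrations respect parity, and $\chi$ is rational up to a scalar on each parity.
\end{proof}

\section{The master space and the formal decomposition}\label{s:master}

\subsection{The master space}
After twisting $V$ and $V'$ by mutually inverse line bundles, we may assume $\cL|_F=\cO_F(1)$. This composes the maps $\Psi_m$ with twists by line bundles on $Z$. In \eqref{main}, such a twist is absorbed by translating $t_m$ by $2\pi i$ times an integral class.

Put $D=c_1(\cL)$ and $H'=c_1(\cO_{F'}(1))$. Let $\rho_l$ and $\sigma_l$ be the Chern roots of $V$ and $V'$, and write
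\[
e_V(x)=\prod_l(\rho_l+x),\qquad e_{V'}(x)=\prod_l(\sigma_l+x).
\]

Let $P$ be the projective completion of $\cL^{-1}$, with $T=\C^*$ scaling the fibers. The copy of $F$ in the zero section has normal bundle $\pi^*(V'\oplus\cO)(-1)$. Blow it up to get $\widetilde W$, with exceptional divisor $\mathcal E=\PP(V)\times_Z\PP(V'\oplus\cO)$. Then contract $\mathcal E$ to $\PP(V'\oplus\cO)$, obtaining a smooth space $W$.

The space $W$ is projective. Indeed, it maps to the projective cone of $(X,\cL)$ relative to $\bar X$, and the strict transform of $-D$ is relatively ample for this map.

The fixed components of $W$ are the divisors $X$ (at infinity) and $X'$, together with a copy of $Z$. If $\lambda$ is the equivariant parameter, then $N_{Z|W}$ has Chern roots $\rho_l+\lambda$ and $\sigma_l-\lambda$. The two GIT quotients of $W$ are $X$ and $X'$. Let $\kappa$ and $\kappa'$ be the Kirwan maps, which are surjective.

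For a class $\beta$ in the degree completion of $H_T^*(W)$, write $\beta_Z(\lambda)\in H^*(Z)[[\lambda]]$ for its restriction to $Z$. Then
\[
\kappa(\lambda)=D,\qquad \kappa(\beta)|_F=\beta_Z(H),\qquad\kappa'(\beta)|_{F'}=\beta_Z(-H').
\]
Set $D'=\kappa'(\lambda)$. Taking the residue of the localization formula on $W$ gives
\begin{equation}\label{wall}
\int_X\kappa(\beta)-\int_{X'}\kappa'(\beta)=\int_Z\Res_{x=0}\frac{\beta_Z(x)}{e_V(x)\,e_{V'}(-x)} .
\end{equation}
Here and below, functions are expanded in the nilpotent Chern roots before residues are taken.

The next lemma lifts the summands of \eqref{sod} to classes whose restrictions to $Z$ are periodic.

\begin{lemma}\label{l:lift}
\begin{enumerate}
\item For $\gamma\in H^*(Z)$ there is a class $\beta$ with $\kappa\beta=\Psi_m\gamma$, $\kappa'\beta=0$, and
\[
\beta_Z(x)=\gamma\, e^{2\pi imx}\prod_l\bigl(1-e^{-2\pi i(\sigma_l-x)}\bigr).
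\]
\item For $\alpha'\in H^*(X')$ there is a class $\beta$ with $\kappa\beta=\UU\alpha'$, $\kappa'\beta=\alpha'$, and
\[
\beta_Z(x)=\sum_{k=0}^{s-1}\gamma_k\,e^{2\pi ikx},\qquad\gamma_k\in H^*(Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The orbits joining $Z$ to $X$ fill out a copy of $\PP(V\oplus\cO)$, disjoint from $X'$. Pushing forward $f\in H^*(Z)[[\lambda]]$ from it gives a class $\beta$ with
\begin{equation}\label{cell}
\kappa\beta=j_*f(H),\qquad\kappa'\beta=0,\qquad\beta_Z=e_{V'}(-\lambda)f(\lambda).
\end{equation}
Part (1) is a special case.

For (2), start with any lift $\beta$ of $\alpha'$. The classes $e^{-2\pi ikH'}$ with $0\le k<s$ form an $H^*(Z)$-basis of $H^*(F')$. Write $\alpha'|_{F'}=\sum\gamma_ke^{-2\pi ikH'}$. Then $\beta_Z-\sum\gamma_ke^{2\pi ik\lambda}$ is divisible by $e_{V'}(-\lambda)$. By \eqref{cell} we can correct $\beta$ so that $\beta_Z$ has the required form.

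It remains to compute $\kappa\beta$. Let $\iota:\Delta\hookrightarrow\widehat X$ be the exceptional divisor, so that $\Delta|_\Delta=-H-H'$. We claim that every $\beta$ satisfies
\begin{equation}\label{star}
\tau'^*\kappa'\beta-\tau^*\kappa\beta=\iota_*\frac{\beta_Z(H)-\beta_Z(-H')}{H+H'} .
\end{equation}
To check this, pull back to the complement of the divisor at infinity in $\widetilde W$. There $\tau'^*\kappa'$ becomes the Kirwan map to $\widehat X$, and $\beta_Z$ becomes the restriction to the middle fixed component $F\subset\mathcal E$. The equivariant cohomology of this space is spanned by $H^*(X)[\lambda]$ and by classes pushed forward from $\mathcal E$. On $H^*(X)[\lambda]$, formula \eqref{star} holds because $\lambda$ maps to $\tau^*D+\Delta$ on $\widehat X$. The pushforward of $g\in H_T^*(\mathcal E)$ is killed by $\kappa$ and restricts to $(\lambda-H)g_F(\lambda)$, so both sides equal $\iota_*g_F(-H')$. This proves the claim.

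For the summand $\gamma_ke^{2\pi ikx}$ of $\beta_Z$, the right side of \eqref{star} is the Riemann--Roch pushforward along $\iota$ of
\[
\gamma_ke^{2\pi ikH}\sum_{l=1}^k\operatorname{Ch}\bigl(\cO_\Delta(l\Delta)\bigr).
\]
Since $k<s$, each $\cO_\Delta(l\Delta)$ is acyclic on the fibers $\PP^{s-1}$ of $\Delta\to F$. Applying $\tau_*(\Td(T\tau)\,\cdot\,)$ to \eqref{star} therefore gives $\UU\alpha'=\kappa\beta$.
\end{proof}

\subsection{The formal decomposition}
Let $A$ denote an ample class on $\bar X$ and its pullbacks. Fix $q>0$. From now on we write the parameters of $X$, $X'$ and the $m$th copy of $Z$ as
\begin{equation}\label{p}
A\log y+D\log q+t,\qquad A\log y+D'\log q+t',\qquad A\log y+t_m .
\end{equation}
The quantum products are power series in $y$ and the remaining parameters. Each coefficient is a finite sum, by the dimension axiom. In each case write $S^{-1}=y^{A/z}M$. We call $y=t=0$ the \emph{extremal point}. Put
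\[
H_\dec=H^*(X')\oplus\bigoplus_mH^*(Z),\qquad u_m=\nu\,q^{1/\nu}e^{-\pi i(2m+s)/\nu}.
\]

For homogeneous $b\in H_T^*(W)$, define
\begin{align*}
I(b)&=q^{D/z}\Bigl(\kappa b+\sum_{d\ge1}q^d\,j_*\frac{b_Z(H+dz)\prod_{k=1}^{d-1}e_{V'}(-H-kz)}{\prod_{k=1}^de_V(H+kz)}\Bigr),\\
I'(b)&=q^{D'/z}\Bigl(\kappa' b+\sum_{d\ge1}q^{-d}\,j'_*\frac{b_Z(-H'-dz)\prod_{k=1}^{d-1}e_{V}(-H'-kz)}{\prod_{k=1}^de_{V'}(H'+kz)}\Bigr).
\end{align*}
Let $I_m(b)$ be the formal saddle point expansion, at $\lambda=u_m/\nu$, of
\begin{equation}\label{Im}
z^{-(r+s+1)/2}\int(e^{-2\pi im}q)^{\lambda/z}\,b_Z(\lambda)\prod_{\delta}(-z)^{-\delta/z}\,\Gamma(-\delta/z)\,d\lambda .
\end{equation}
Here $\delta$ runs over the roots $\rho_l+\lambda$ and $\sigma_l-\lambda$. Each Gamma function is replaced by its Stirling series. At the saddle point the branches are
\[
\log\lambda=\frac{\log q-(2m+s)\pi i}{\nu},\qquad \log(-\lambda)=\log\lambda-\pi i .
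\]

\begin{theorem}[Gu--Yu--Yu; Iritani for $s=1$]\label{t:formal}
There are formal series $t'(y,t)$ and $t_m(y,t)$, with invertible Jacobian in $t$, and an invertible matrix
\[
\Theta\in\operatorname{Hom}(H^*(X),H_\dec)[[z,y,t]].
\]
The matrix $\Theta$ intertwines the quantum connection of $X$, in all directions including $z$, with the direct sum of the pulled-back connections of $X'$ and $Z$. It preserves the pairings $(f(-z),g(z))$. Using the subscript $0$ for values at the extremal point:
\begin{enumerate}
\item The class $t'_0$ lies in degrees at least $4$, and the degree zero part of $t_{m,0}$ is $u_m$. The parts of $t'_0$ and $t_{m,0}$ of degree at least $4$ tend to zero as $q\to\infty$.
\item The vectors $\phi_b=M_{X,0}^{-1}I(b)$ span $H^*(X)[z]$ over $\C[z]$, and
\[
M_{\dec,0}\,\Theta_0\,\phi_b=\bigl(I'(b),\ (c_mI_m(b))_m\bigr)
\]
for nonzero constants $c_m$.
\end{enumerate}
\end{theorem}

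This is the theorem of \cite[\S1.4, \S5]{GYY} on $\C^*$-actions with weights $\pm1$ and three fixed components, applied to $W$. There $\Theta$ is defined as a composite of Fourier transforms of the equivariant quantum $D$-module of $W$. The series $I$ and $I'$ are the two discrete transforms at the extremal point, and the $I_m$ are the continuous ones. For $s=1$ these formulas are written out in \cite[\S5.8]{Ir23} and \cite[\S3]{Ir26a}. No mirror map occurs for $X$, because $r\ge2$ and $r>s$ give $q^{-D/z}I(1)=1+O(z^{-2})$.

\section{Asymptotics at the extremal point}\label{s:asym}

Let $\Phi_0=M_{X,0}^{-1}z^{-\mu}z^{c_1}\hG_X$. Define $\Phi_{\dec,0}=\Phi'_0\oplus\bigoplus_m\Phi_{m,0}$ in the same way.

We have $M_{Z,0}=e^{t_{m,0}/z}$. Also, $M_{X',0}$ is polynomial in $1/z$, since $c_1(X')$ is nonpositive on the contracted curves and $t'_0$ has degree at least $4$. Therefore
\begin{equation}\label{moderate}
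\Phi'_0,\quad e^{u_m/z}\Phi_{m,0},\quad\text{and their inverses are polynomial in }z^{\pm1/2}\text{ and }\log z .
\end{equation}
Set $\theta_*=(1-s)\pi/\nu$.

\begin{prop}\label{p:asym}
As $z\to0$, the following expansions hold to all orders, with constants $c'_m\neq0$:
\begin{align}
\Phi_0\,\UU\alpha'&\sim\Theta_0^{-1}\Phi'_0\,\alpha',&&\Bigl|\arg z-\theta_*\Bigr|<\frac\pi2+\frac\pi\nu,\label{as1}\\
\Phi_0\,\Psi_m\gamma&\sim c'_m\,\Theta_0^{-1}\Phi_{m,0}\,\gamma,&&\bigl|\nu\arg z+(2m+s)\pi\bigr|<\bigl(\nu+\tfrac12\bigr)\pi.\label{as2}
\end{align}
Each of these sectors contains $\theta_*$.
\end{prop}

\begin{proof}
The last assertion follows from $|2m+1|\le\nu$. By Theorem~\ref{t:formal}, it suffices to prove the expansions after pairing with every $\phi_b(-z)$. Unitarity gives
\[
\mathcal Z(b,\alpha):=\bigl(\phi_b(-z),\Phi_0\alpha\bigr)=\bigl(I(b)|_{z\to-z},\ z^{-\mu}z^{c_1}\hG_X\alpha\bigr).
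\]
Define $\mathcal Z'(b,\alpha')$ and $\mathcal Z_m(b,\gamma)$ by the same formula on $X'$ and $Z$, using $I'$ and $I_m$. Since $\Theta_0$ preserves pairings, these are the corresponding pairings with the right sides of \eqref{as1} and \eqref{as2}, up to the constants.

\smallskip
\emph{Step 1: residues.} Let $b$ have degree $2\ell$. Put $w=qz^{-\nu}$ and $c=c_1(Z)+c_1(V)+c_1(V')$, and set
\[
G(x)=z^{c}\,\hG_Z\,b_Z(x)\,w^{-x}\prod_l\Gamma(\rho_l+x)\prod_l\Gamma(\sigma_l-x).
\]
Let $\beta$ be one of the lifts in Lemma~\ref{l:lift}, so that $\beta_Z$ has period $1$. On $F$ we have
\[
c_1(X)=\nu H+c,\qquad\hG_X=\hG_Z\prod_l\Gamma(1+\rho_l+H)\prod_l\Gamma(1+\sigma_l-H),
\]
and $\pi_*f(H)=\Res_{x=0}f(x)/e_V(x)$. Using homogeneity and $\Gamma(x+1)=x\Gamma(x)$, and arguing symmetrically on $F'$, we find
\begin{align*}
z^{n/2-\ell}\mathcal Z(b,\kappa\beta)&=\int_X\kappa(\eta)+\sum_{d\ge1}\int_Z\Res_{x=-d}G\beta_Z,\\
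z^{n/2-\ell}\mathcal Z'(b,\kappa'\beta)&=\int_{X'}\kappa'(\eta)-\sum_{d\ge1}\int_Z\Res_{x=d}G\beta_Z .
\end{align*}
Here $\eta=q^{-\lambda}z^{c_1^T(W)}\hG^T_W\,b\,\beta$. By \eqref{wall}, the two integrals of $\eta$ differ by $\int_Z\Res_{x=0}G\beta_Z$. Hence
\begin{equation}\label{res}
z^{n/2-\ell}\mathcal Z(b,\kappa\beta)=\int_{X'}\kappa'(\eta)+\sum_{d\ge0}\int_Z\Res_{x=-d}G\beta_Z .
\end{equation}

\smallskip
\emph{Step 2: the zero eigenvalue.} Take $\beta$ as in Lemma~\ref{l:lift}(2). By Stirling's formula, $G(x)e^{2\pi ikx}$ decays exponentially on vertical lines when
\[
|\arg w-2\pi k|<\tfrac12(r+s)\pi .
\]
This holds for all $0\le k<s$ exactly in the sector of \eqref{as1}. Since $r>s$, the contour can be closed to the left, and the sum in \eqref{res} equals
\[
\frac1{2\pi i}\int_{\re x=1/2}\int_ZG\beta_Z\,dx .
\]
Now move the contour to $\re x=L+\frac12$. This produces the first $L$ residues in the formula for $\mathcal Z'$. The remaining integral is $O(|w|^{-L-1/2})$, up to powers of $\log z$. Thus $\mathcal Z(b,\UU\alpha')\sim\mathcal Z'(b,\alpha')$, which proves \eqref{as1}.

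\smallskip
\emph{Step 3: the nonzero eigenvalues.} Take $\beta$ as in Lemma~\ref{l:lift}(1), so that $\kappa'\eta=0$. Put $w_m=e^{-\pi i(2m+s)}w$. The reflection formula gives
\[
G\beta_Z=(2\pi i)^se^{-\pi ic_1(V')}z^c\,\hG_Z\,b_Z(x)\,\gamma\;w_m^{-x}\,\frac{\prod_l\Gamma(\rho_l+x)}{\prod_l\Gamma(1-\sigma_l+x)} .
\]
So \eqref{res} is a finite combination of derivatives of the Meijer function $G^{r,0}_{s,r}(w_m)$ in $\log w_m$ and in its parameters. By Barnes's theorem \cite[\S5.7]{Luke}, this function has a single expansion of the form
\[
e^{-\nu w_m^{1/\nu}}\,w_m^{\vartheta}\sum_{k\geq0} a_kw_m^{-k/\nu}
\]
throughout $|\arg w_m|<(\nu+\frac12)\pi$, locally uniformly in the parameters.

We may therefore compute the expansion on the ray $\arg w_m=0$. There it is obtained by applying Laplace's method on the vertical line through the saddle point $x=w_m^{1/\nu}$, where Stirling's series is valid. The Stirling series of
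\[
\frac{2\pi i\,e^{-\pi i(\sigma_l-x)}}{\Gamma(1-\sigma_l+x)}
\]
is that of $\Gamma(\sigma_l-x)$ with $\log(-x)=\log x-\pi i$. The expansion of \eqref{res} is thus a nonzero multiple of the formal saddle point expansion of $\int\!\int_ZG(x)\gamma e^{2\pi imx}dx$, with this branch.

On the other hand, replace $z$ by $-z$ in \eqref{Im}, pair with $z^{-\mu}z^{c_1(Z)}\hG_Z\gamma$, and substitute $\lambda=zx$. Since $n=\dim Z+r+s-1$, the result is a nonzero multiple of $z^{\ell-n/2}$ times the same formal integral. The constants do not depend on $b$ or $\gamma$. This proves \eqref{as2}.
\end{proof}

\section{Deformation to big quantum cohomology}\label{s:glue}

Assume now that the quantum cohomologies of $X'$ and $Z$ converge. By Theorem~\ref{t:formal}, we may use
\[
\mathbf x=\bigl(y,\ t'-t'_0,\ (t_m-t_{m,0})_m\bigr)
\]
as formal coordinates, with $t=t(\mathbf x)$.

Choose $q$ large. The class $-D'$ is ample over $\bar X$, and $A$ is ample on $Z$. Together with Theorem~\ref{t:formal}(1), this shows that the parameters \eqref{p} lie in $\cU_{X'}$ and $\cU_Z$ for small $\mathbf x$ with $y\ne0$. It also shows that the direct sum connection is holomorphic near $\mathbf x=0$.

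\subsection{Birkhoff factorization}
Normalize the fundamental solutions by
\[
N_X=M_{X,0}^{-1}M_X,\qquad N=M_{\dec,0}^{-1}M_\dec .
\]
Their Taylor coefficients in $\mathbf x$ are polynomials in $1/z$, and both equal $1$ at $\mathbf x=0$ and at $z=\infty$. The series $N$ converges, while $N_X$ is so far only formal.

Cup product with $A$ commutes with $M_{X,0}$, $M_{\dec,0}$ and $\Theta_0$. Flatness of $\Theta$ therefore gives $N\Theta=\Theta_0N_X$. Equivalently,
\begin{equation}\label{birk}
N_X^{-1}\cdot\Theta_0^{-1}N\Theta_0\quad\text{contains no negative powers of }z.
\end{equation}
By uniqueness of formal Birkhoff factorization, these properties determine $N_X$.

We need one estimate on $N$. For every $\epsilon>0$ there is a neighborhood of $\mathbf x=0$ on which
\begin{equation}\label{small}
\|N^{\pm1}\|\le Ce^{\epsilon/|z|},\qquad0<|z|\le1 .
\end{equation}
Indeed, on each of the $\nu+1$ blocks, $M^{-1}z^{-\mu}z^{c_1}$ solves the equation in $z$. If $u$ is the eigenvalue of that block at $\mathbf x=0$, then $E\star-\,u$ is nilpotent there. In a suitable norm it is therefore smaller than $\epsilon/3$ near $\mathbf x=0$. Now apply Gronwall's inequality from $|z|=1$. The scalar factors $e^{\pm u/z}$ cancel in $N$, which gives \eqref{small}.

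\subsection{A $\bar\partial$-problem}
By the Hukuhara--Turrittin theorem \cite{Was}, a punctured disc $0<|z|\le r_0$ is covered by finitely many sectors $\Sigma_k$ with the following property. On each $\Sigma_k$ there is a holomorphic isomorphism $\Theta^{(k)}(z)$ between the two connections at $\mathbf x=0$, asymptotic to $\Theta_0$.

On overlaps, $K_{kl}=\Theta^{(k)}(\Theta^{(l)})^{-1}-1$ is flat and asymptotic to zero. By \eqref{moderate}, each nonzero block of $K_{kl}$ is an exponential $e^{(u-v)/z}$ times a matrix whose norm lies between two powers of $|z|$. After shrinking the sectors slightly, there is therefore a $\delta_0>0$ with
\begin{equation}\label{gap}
\|K_{kl}\|\le Ce^{-\delta_0/|z|}.
\end{equation}
The point of the next proof is that the fixed decay \eqref{gap} dominates the arbitrarily slow growth \eqref{small}.

\begin{prop}\label{p:glue}
For small $\mathbf x$, the series $N_X$ converges to a holomorphic function of $\mathbf x$ and $z\in\PP^1\setminus\{0\}$. On each $\Sigma_k$,
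\begin{equation}\label{compare}
N_X^{-1}=B_k\,(\Theta^{(k)})^{-1}N^{-1}\,\Theta^{(k)},
\end{equation}
where $B_k$ and $B_k^{-1}$ are bounded.
\end{prop}

\begin{proof}
Put $Y_k=(\Theta^{(k)})^{-1}N\Theta^{(k)}$. On overlaps,
\[
Y_k^{-1}Y_l-1=(\Theta^{(k)})^{-1}\bigl(N^{-1}K_{kl}N-K_{kl}\bigr)\Theta^{(l)} .
\]
Take $\epsilon=\delta_0/4$ in \eqref{small}. The right side is then $O(e^{-\delta_0/2|z|})$, uniformly in $\mathbf x$. It vanishes at $\mathbf x=0$, so by the Schwarz lemma it is $O(|\mathbf x|\,e^{-\delta_0/2|z|})$.

Choose a partition of unity $\psi_l(\arg z)$ subordinate to the sectors. For $|z|\le r_0/2$ set $Y=\sum_l\psi_lY_l$. Using a radial cutoff, interpolate linearly to $Y=1$ for $|z|\ge r_0$. Then $Y$ is smooth in $z\neq0$ and holomorphic in $\mathbf x$. Near $z=0$ on $\Sigma_k$ we have $Y=Y_k(1+R_k)$, with $R_k$ and $\bar\partial R_k$ uniformly $O(|\mathbf x|)$. Hence, for small $\mathbf x$, the matrix $Y$ is invertible, and
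\[
\omega=Y^{-1}\,\partial Y/\partial\bar z
\]
is supported in $|z|\le r_0$ with $\sup\|\omega\|=O(|\mathbf x|)$.

The Cauchy transform $\mathcal T$ is bounded in the supremum norm on functions supported in this disc. So the equation $Q=1+\mathcal T(Q\omega)$ is solved by a Neumann series. The solution is holomorphic in $\mathbf x$ and uniformly close to $1$. It satisfies $\partial Q/\partial\bar z=Q\omega$ and $Q(\infty)=1$. Therefore
\[
\cN=YQ^{-1}
\]
is holomorphic on $\PP^1\setminus\{0\}$, and it equals $1$ at $z=\infty$ and at $\mathbf x=0$. Near $z=0$, the matrix $B_k:=\cN^{-1}Y_k=Q(1+R_k)^{-1}$ is bounded with bounded inverse.

Now take Taylor coefficients in $\mathbf x$. Those of $B_k^{\pm1}$ are bounded, by Cauchy's estimates. Those of $Y_k$ are asymptotic to those of $\Theta_0^{-1}N\Theta_0$, so they grow at most like powers of $1/z$. The coefficients of $\cN=Y_kB_k^{-1}$ are therefore polynomials in $1/z$. Boundedness of $B_k$ then says that $\cN^{-1}\Theta_0^{-1}N\Theta_0$ has no negative powers of $z$. By \eqref{birk}, the Taylor series of $\cN$ is $N_X$.
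\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
We have $N_X1=1+t(\mathbf x)/z+O(z^{-2})$, so $t(\mathbf x)$ converges. Thus $\mathbf x\mapsto(y,t)$ is a local biholomorphism, and
\[
\phi\,\star=zN_X^{-1}\partial_\phi N_X
\]
is holomorphic near $y=t=0$.

We check that this gives absolute convergence. Consider a coefficient of order $k$ in $y$ and of order $l$ in the coordinates of degree at least $4$. It is a finite sum $\sum_d a_de^{t_2\cdot d}$, bounded by $C^{1+k+l}$ on a fixed ball in $H^2(X)$. The classes $d$ that occur have $A\cdot d=k$ and $c_1(X)\cdot d=O(1+l)$. Since $c_1(X)$ plus a large multiple of $A$ is ample, they have size $O(1+k+l)$. A Laurent polynomial of degree $L$ that is bounded by $1$ on a fixed ball has coefficients of total size at most $C_1^{1+L}$. Hence $\sum_d|a_d|\le C_2^{1+k+l}$. This proves (1), and shows that the points \eqref{p} lie in $\cU_X$ for small $t$ and small $y\ne0$.

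For (2), take $\theta\neq\theta_*$ close to $\theta_*$. Then Proposition~\ref{p:asym} applies, and the numbers $0$ and $\re(u_me^{-i\theta})$ are distinct. Order the blocks of $H_\dec$ by these numbers. Let $\Sigma_k$ contain the ray $\theta$, and let
\[
J=\UU\oplus\bigoplus_m\Psi_m:H_\dec\longrightarrow H^*(X).
\]
This map is an isomorphism by \eqref{sod}, and it commutes with $A$. By flatness, there is a constant matrix $C_\theta$ such that
\[
\Theta^{(k)}\Phi_0J=\Phi_{\dec,0}\,C_\theta .
\]

For $\alpha'\in H^*(X')$, the flat section $\Theta^{(k)}\Phi_0\UU\alpha'-\Phi'_0\alpha'$ decays faster than every power of $z$ along the ray, by \eqref{as1}. By \eqref{moderate}, it lies in the blocks strictly above that of $X'$. The same reasoning applies to \eqref{as2} after multiplication by $e^{u_m/z}$. Thus $C_\theta$ is block triangular, with nonzero scalars on the diagonal.

Now fix a small $y\ne0$ and a value of $\log y$. At the parameters \eqref{p} we have
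\[
\Phi_X=N_X^{-1}\Phi_0\,y^{-A},\qquad\Phi_\dec=N^{-1}\Phi_{\dec,0}\,y^{-A}.
\]
So \eqref{compare} gives
\begin{equation}\label{final}
\Phi_XJ=B_k(\Theta^{(k)})^{-1}\;\Phi_\dec\;\bigl(y^AC_\theta\,y^{-A}\bigr).
\end{equation}
The factor $B_k(\Theta^{(k)})^{-1}$ is bounded with bounded inverse, so it does not change growth rates. The last factor is again block triangular with scalar diagonal. For small $\mathbf x$ the spectra of the blocks stay separated in the direction $\theta$, so this factor preserves the Stokes filtration of the direct sum. This proves \eqref{main}, with $B$ a small ball in $t$.

The argument is uniform for nearby $\theta$. Finally, $\Theta|_{z=0}$ conjugates the two operators $E\star$ formally, so their characteristic polynomials agree. This gives the statement about spectra. \qed

\subsection{Proof of Theorem~\ref{thm:B}}
Choose $t\in B\cap\cU_X^\circ$ with $t'\in\cU_{X'}^\circ$ and all $t_m\in\cU_Z^\circ$. Choose a general $\theta$ in the interval of Theorem~\ref{thm:A}.

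By \eqref{main}, each step $F_a^X$ is the sum of several entire blocks and one step of the Stokes filtration of a further block. By hypothesis, that step is $H(\cC)$ for an admissible subcategory $\cC$ of $D^b(X')$ or $D^b(Z)$. Let $\cD_a$ be generated by the image of $\cC$ and by the components of \eqref{sod} belonging to the entire blocks. It is admissible, and $H(\cD_a)=F_a^X$. These subcategories form a chain whose quotients are the components for $X'$ and for the $\nu$ copies of $Z$. Proposition~\ref{p:onepoint} now gives (1), and (2) follows from (1).

The isomorphism $J$ preserves the rational structures. So \eqref{main} shows that the filtration of $X$ at $(t,\theta)$ is rational exactly when those of $X'$ and $Z$ at $(t',\theta)$ and $(t_m,\theta)$ are. Proposition~\ref{p:onepoint}, applied to all three varieties, gives (3). \qed

\section{Examples}\label{s:ex}

Projective space has convergent quantum cohomology and satisfies Gamma Conjecture II \cite{GGI}. By Theorem~\ref{thm:B}, the same holds for any variety that can be carried to projective space by a sequence of primitive standard flips with point centers.

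\begin{proof}[Proof of Corollary~\ref{cor}]
(1) By \cite{Cas}, this variety is the moduli space of rank two parabolic bundles on $\PP^1$ with $2g+1$ marked points and the central weight. The central weight gives the anticanonical polarization.

Move the weight along a general segment toward a wall beyond which the moduli space is empty. The last nonempty space is $\PP^{2g-2}$. At each earlier wall there is a single strictly polystable bundle $L_1\oplus L_2$, and the projectivizations of the two parabolic extension groups are exchanged \cite{Bau,Tha}. This is a standard flip with a point as center. Since we move away from the anticanonical weight, $r>s$.

The flip is also primitive. Let $\mathsf l$ be the parabolic line in the fiber $\mathsf E$ of the bundle at a marked point. The group $\operatorname{Aut}(L_1\oplus L_2)/\C^*$ acts on $\operatorname{Hom}(\mathsf l,\mathsf E/\mathsf l)$ with weight $\pm1$. The associated line bundle therefore has degree $\pm1$ on the flipping lines.

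(2) The Fano model is carried to the blow-up of $\PP^4$ by $36$ flips, each replacing a plane with normal bundle $\cO(-1)^{\oplus2}$ by a line \cite{CCF}. These have $\nu=1$, so they are primitive. Eight blow-downs to points then lead to $\PP^4$.
\end{proof}

\begin{thebibliography}{HYZZ}
\bibitem[Bau]{Bau} S. Bauer, \emph{Parabolic bundles, elliptic surfaces and $SU(2)$-representation spaces of genus zero Fuchsian groups}, Math. Ann. 290 (1991).
\bibitem[BFR]{BFR} P. Belmans, L. Fu, T. Raedschelders, \emph{Derived categories of flips and cubic hypersurfaces}, Proc. Lond. Math. Soc. 125 (2022).
\bibitem[BO]{BO} A. Bondal, D. Orlov, \emph{Semiorthogonal decomposition for algebraic varieties}, arXiv:alg-geom/9506012.
\bibitem[Cas]{Cas} C. Casagrande, \emph{Rank 2 quasiparabolic vector bundles on $\PP^1$ and the variety of linear subspaces contained in two odd-dimensional quadrics}, Math. Z. 280 (2015).
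\bibitem[CCF]{CCF} C. Casagrande, G. Codogni, A. Fanelli, \emph{The blow-up of $\PP^4$ at 8 points and its Fano model, via vector bundles on a del Pezzo surface}, Rev. Mat. Complut. 32 (2019).
\bibitem[CIJ]{CIJ} T. Coates, H. Iritani, Y. Jiang, \emph{The crepant transformation conjecture for toric complete intersections}, Adv. Math. 329 (2018).
\bibitem[Cot]{Cot} G. Cotti, \emph{Degenerate Riemann--Hilbert--Birkhoff problems, semisimplicity, and convergence of WDVV-potentials}, Lett. Math. Phys. 111 (2021).
\bibitem[GGI]{GGI} S. Galkin, V. Golyshev, H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
\bibitem[GYY]{GYY} Z. Gu, S. Yu, T. Y. Yu, \emph{Quantum cohomology of variations of GIT quotients and flips}, arXiv:2508.15770.
\bibitem[HYZZ]{HYZZ} T. Hinault, T. Y. Yu, C. Zhang, S. Zhang, \emph{Decomposition and framing of F-bundles and applications to quantum cohomology}, preprint (2024).
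\bibitem[HR]{HR} K. Hori, M. Romo, \emph{Exact results in two-dimensional $(2,2)$ supersymmetric gauge theories with boundary}, arXiv:1308.2438.
\bibitem[HKLS]{HKLS} J. Hu, H.-Z. Ke, C. Li, Z. Su, \emph{Gamma conjecture II via global Gamma-I}, arXiv:2606.07418.
\bibitem[Ir09]{Ir09} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).
\bibitem[Ir20]{Ir20} H. Iritani, \emph{Global mirrors and discrepant transformations for toric Deligne--Mumford stacks}, SIGMA 16 (2020).
\bibitem[Ir23]{Ir23} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem[Ir26a]{Ir26a} H. Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.
\bibitem[Ir26b]{Ir26b} H. Iritani, \emph{Convergence of Gromov--Witten potentials by localization}, arXiv:2611.41362.
\bibitem[KKP]{KKP} L. Katzarkov, M. Kontsevich, T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).
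\bibitem[Kuz]{Kuz} A. Kuznetsov, \emph{Base change for semiorthogonal decompositions}, Compos. Math. 147 (2011).
\bibitem[Luk]{Luke} Y. Luke, \emph{The special functions and their approximations}, Vol. I, Academic Press, 1969.
\bibitem[McL]{McL} M. McLean, \emph{Bounds for genus zero Gromov--Witten invariants}, arXiv:2606.16997.
\bibitem[MX]{MX} T. Milanov, X. Xia, \emph{Reflection vectors and quantum cohomology of blowups}, SIGMA 20 (2024).
\bibitem[SaSh]{SaSh} F. Sanda, Y. Shamoto, \emph{An analogue of Dubrovin's conjecture}, Ann. Inst. Fourier 70 (2020).
\bibitem[SS]{SS} Y. Shen, M. Shoemaker, \emph{Quantum spectrum and Gamma structure for standard flips}, arXiv preprint (2025).
\bibitem[Tha]{Tha} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).
\bibitem[Was]{Was} W. Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.
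\end{thebibliography}

\end{document}
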